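\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Griff}{\operatorname{Griff}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\AJ}{\operatorname{AJ}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Detecting cycles on Calabi--Yau threefolds]
{Detecting cycles on Calabi--Yau threefolds by $p$-adic periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
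We prove that the Griffiths group of every smooth projective threefold with
trivial canonical bundle, over an algebraically closed field of characteristic
zero, has infinite rank. The result covers all abelian threefolds and all
Calabi--Yau threefolds, including the rigid ones and those defined over number
fields.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth quintic hypersurface in $\mathbb P^4_{\C}$. A cycle of
codimension two on $X$ which is homologous to zero need not be algebraically
equivalent to zero. The difference is measured by the Griffiths group
$$\Griff^2(X)=\CH^2(X)_{\hom}/\CH^2(X)_{\mathrm{alg}}.$$
For a very general quintic, Griffiths [Gri] found an element of infinite order
in this group, and Clemens [C1] showed that its rank is infinite. Infinite rank
was later established by Nori [No] for a very general abelian threefold, and by
Voisin [V2] for a very general deformation of any nonrigid Calabi--Yau
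threefold. In all these proofs $X$ moves in a family. They do not decide the
question for a given $X$, and they are not available when $X$ is rigid.

For threefolds over number fields the question is arithmetic. The conjectures
of Beilinson and Bloch tie the cycles of codimension two to the central zeros
of the $L$-functions of $H^3(X)$, cf.\ [Bl]. The first nontrivial examples are
due to Harris [H] and Bloch [Bl]. Infinite generation over $\overline\Q$ was
obtained for certain modular threefolds and triple products of elliptic curves
by Schoen [S1], [S2] and Scavia [Sc]. These results depend on cycles which can
be written down because of the special geometry of $X$.

Our aim is to settle the question for all threefolds with trivial canonical
bundle, with no assumption of generality and no special geometry.

\begin{thmA}[Theorem \ref{main}]
Let $X$ be a smooth projective threefold with trivial canonical bundle over an
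algebraically closed field of characteristic zero. Then
$\Griff^2(X)\otimes\Q$ has infinite dimension.
\end{thmA}

We separate cycles by their fields of definition. Let $\Omega$ be a nowhere
vanishing $3$-form on $X$. When $X$ and $\Omega$ are defined over $\Q_p$ and
$X$ has good reduction, the $p$-adic Abel--Jacobi map, evaluated at $\Omega$,
gives a homomorphism
$$a\colon \Griff^2(X_{\overline\Q_p})\longrightarrow\overline\Q_p.$$
It sends the cycles defined over $\Q_p$ into $\Q_p$. Any finite set of cycles
is defined over a finitely generated field, so Theorem A is a consequence of
the following statement.

\begin{thmB}[Theorem \ref{ramified}]
Assume that $X$ and $\Omega$ are defined over a finitely generated field $k$ of
characteristic zero. For infinitely many primes $p$ there is an embedding
$k\to\Q_p$ such that $X$ has good reduction and the image of $a$ is not
contained in the maximal unramified extension of $\Q_p$.
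\end{thmB}

Following Voisin [V1], [V2], we look for cycles among the divisors on ample
surfaces $S\subset X$. A cohomology class of $S$ becomes algebraic at the
critical points of a relative period $W=\int\Omega$, cf.\ [C2]. We start with
one nondegenerate critical point and reduce it modulo a prime $p$, chosen by
the Chebotarev density theorem. We then find a second critical point, with the
same reduction, over a ramified extension of $\Q_p$. It is an analogue of the
quasi-canonical liftings of Gross [Gro]. The corresponding divisor is supplied
by the theorem of Berthelot and Ogus [BO], which Maulik and Poonen [MP] used to
study Picard numbers in a residue disc. The main step is the computation of the
new critical value modulo $p$, by means of Katz's formula for the
$p$-curvature. The answer involves the Taylor coefficients of the Legendre
transform of $W$.

To control these coefficients we use the Ax--Schanuel theorem of
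Bl\'azquez-Sanz, Casale, Freitag and Nagloo [BCFN]. The same argument reproves
the existence of nondegenerate critical points, which is due to Voisin [V1] and
Totaro [T]. The idea of producing Hodge classes from an Ax--Schanuel theorem
comes from [BKU], [ES] and [KU].

For threefolds over number fields we obtain more than infinite rank.

\begin{thmC}[Theorem \ref{galois}]
Let $X$ be a smooth, projective, geometrically connected threefold with trivial
canonical bundle over a number field $k$. Then the action of
$\operatorname{Gal}(\bar k/k)$ on $\Griff^2(X_{\bar k})\otimes\Q$ has infinite
image.
\end{thmC}

In Theorem A it is not enough that the canonical bundle be numerically trivial.
For the product of an Enriques surface and an elliptic curve the group
$\Griff^2\otimes\Q$ vanishes by [BS, Theorem 1]. Note also that our cycles are
detected $p$-adically, and we make no claim about their images in the complex
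intermediate Jacobian.

\section{Relative periods of ample surfaces}

\subsection*{Notation}
\begin{itemize}
\item[$X$] is a smooth, connected, projective threefold over $\C$
\item[$\Omega$] is a nowhere vanishing holomorphic $3$-form on $X$
\item[$L$] is a sufficiently high power of an ample line bundle on $X$
\item[$B$] is the set of smooth members of $|L|$, and $N=\dim B$
\item[$S_b$] is the surface corresponding to $b\in B$, and $U_b=X\setminus S_b$
\item[$H_b$] is the kernel of the Gysin map $H^2(S_b,\C)\to H^4(X,\C)$, and
$r=\dim H_b$
\item[$F^i$] denotes the Hodge filtration
\item[$E_b$] $=H^3(X,S_b;\C)$, the dual of $H^3(U_b,\C)$
\item[$\Omega_b$] is the class in $F^3E_b$ defined by $\Omega$
\item[$\nabla$] is the Gauss--Manin connection on the bundles $H$ and $E$ over
$B$.
\end{itemize}

The space $H^2(S_b,\C)$ is the orthogonal sum of $H^2(X,\C)$ and $H_b$. The
intersection form $\la\ ,\ \ra$ is nondegenerate on $H_b$, and
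$F^1H_b=(F^2H_b)^\perp$. We have the exact sequence
\begin{equation}\label{seq}
0\longrightarrow H_b\longrightarrow E_b\longrightarrow H^3(X,\C).
\end{equation}
The fibre of $E_b$ over the class of $\Omega$ is the affine space
$A_b=\Omega_b+H_b$. Parallel transport acts on these spaces by affine
isometries. We denote by $G_b\cong H_b\rtimes O(H_b)$ the group of all affine
isometries of $A_b$. We write $\nabla\Omega$ for the derivative of the section
$b\mapsto\Omega_b$.

\begin{lemma}\label{tangent}
The map $v\mapsto\nabla_v\Omega$ is an isomorphism from $T_bB$ onto $F^2H_b$.
\end{lemma}

\begin{proof}
By \eqref{seq} we have $\nabla_v\Omega\in H_b$. Let $S_b=\{f=0\}$, let $v$ be
given by $g\in H^0(X,L)/\C f$, and let $\nu$ be the corresponding normal vector
field. If $\Gamma$ is a $3$-chain whose boundary moves with $S_b$, then the
derivative of $\int_\Gamma\Omega$ is $\int_{\partial\Gamma}\iota_\nu\Omega$.
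Hence, up to sign, $\nabla_v\Omega$ is the class of the $2$-form
$\iota_\nu\Omega=\pm\operatorname{Res}(g\Omega/f)$. The residue sequence
identifies $H^0(X,L)/\C f$ with the kernel of
$H^0(S_b,K_{S_b})\to H^1(X,K_X)$, which is $F^2H_b$.
\end{proof}

We call $b$ Hodge generic if the Mumford--Tate group of the mixed Hodge
structure $E_b$ is the generic one. This holds outside a countable union of
proper analytic subsets of $B$. We use four known properties of the family.

\begin{itemize}
\item[($A_1$)] The period map of $H$ is an immersion.
\item[($A_2$)] The monodromy group of $H$ is Zariski dense in $O(H_b)$.
\item[($A_3$)] The group $H_3(X,S_b)$ is generated by Lefschetz thimbles, and
each thimble is sent to its negative by a monodromy transformation.
\item[($A_4$)] Let $T\subset B$ be a smooth, connected, locally closed
subvariety and let $t\in T$ be Hodge generic. The identity component of the
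algebraic monodromy group of $E|_T$ at $t$ is a normal subgroup of the
Mumford--Tate group of $E_t$.
\end{itemize}

For ($A_1$), the infinitesimal Torelli theorem holds for $S_b$ by Green [Gre],
so it suffices to see that the Kodaira--Spencer map is injective on $T_bB$.
Since $H^1(X,T_X\otimes L^{-1})=0$, a normal field $\nu$ in its kernel comes
from a vector field on $X$. Then $\iota_\nu\Omega$ lies in
$H^2(X,\C)\cap H_b=0$, so $\nu=0$. Note that ($A_1$) implies
$H_b^{1,1}\neq0$. Thus $r>2N\geq4$, and the Lie algebra of $SO(H_b)$ is simple.
By the theorem of the fixed part, ($A_1$) also implies that $H$ has infinite
monodromy on every subvariety of positive dimension. This gives ($A_2$),
because the monodromy is finite or Zariski dense by [D, 4.4.1]. Property
($A_3$) is classical Lefschetz theory, cf.\ [L, \S\S5--6], and ($A_4$) is
[A, Theorem 1].

\begin{lemma}\label{monodromy}
Let $T\subset B$ be an irreducible closed subvariety of positive dimension
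which contains a Hodge generic point. For $t$ in the smooth locus of $T$, the
Zariski closure of the monodromy of $A_t$ over this locus contains the identity
component $G_t^\circ$.
\end{lemma}

\begin{proof}
Take first $T=B$, and let $M\subset G_t$ be the Zariski closure in question. By
($A_2$) it maps onto $O(H_t)$, so $M\cap H_t$ is $0$ or $H_t$. In the first
case $M$ is reductive, and therefore it fixes a point of $A_t$. By ($A_3$) an
invariant element of $E_t$ vanishes on all thimbles, hence is zero. But
$0\notin A_t$. Thus $M=G_t$.

In general we may choose $t$ Hodge generic. By ($A_4$), applied to $B$ and to
the smooth locus of $T$, the connected algebraic monodromy group over $T$ is
normal in $G_t^\circ$. Its image in $SO(H_t)$ is nontrivial, so it is all of
$SO(H_t)$. Taking commutators with translations we see that the group also
contains $H_t$.
\end{proof}

The next lemma is a special case of [BCFN, Theorem A]. We recall the argument,
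which is short in the case of curves.

\begin{lemma}\label{AS}
Let $G$ be a linear algebraic group whose Lie algebra satisfies
$[\mathfrak g,\mathfrak g]=\mathfrak g$. Let $P\to T$ be a principal $G$-bundle
with a flat algebraic connection over a smooth irreducible variety, and assume
that the Zariski closure of the monodromy contains $G^\circ$. Let $\gamma$ be a
nonconstant germ of a horizontal holomorphic curve in $P$ whose projection is
Zariski dense in $T$. Then the Zariski closure $Y$ of $\gamma$ has dimension
greater than $\dim G$.
\end{lemma}

\begin{proof}
Suppose that $\dim Y\leq\dim G$. Let $\alpha$ be the restriction to $Y$ of the
$\mathfrak g$-valued connection form, and let $d$ be its generic rank. Since
$\alpha(\gamma')=0$, we have $d<\dim G$. Choose a basis of $\mathfrak g$ such
that the components $\alpha_1,\dots,\alpha_d$ are generically independent, and
write $\alpha_j=\sum_{i\leq d}f_{ij}\alpha_i$ with $f_{ij}\in\C(Y)$. By
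flatness each $d\alpha_j$ is a linear combination of the forms
$\alpha_u\wedge\alpha_v$, so its contraction with $\gamma'$ is zero.
Differentiating and contracting we get $\sum_i df_{ij}(\gamma')\alpha_i=0$.
Hence the $f_{ij}$ are constant on $\gamma$, and therefore on $Y$.

Thus $\alpha$ takes its values in a fixed subspace
$\mathfrak h\subset\mathfrak g$ of dimension $d$, which is a subalgebra by
flatness. By Chevalley's theorem $\mathfrak h$ and its algebraic hull have the
same derived algebra. So the hull is the Lie algebra of a subgroup $G'$ with
$\dim G'<\dim G$. The image of $Y$ in $P/G'$ is horizontal and dominates $T$.
It gives a finite orbit of the monodromy in $G/G'$, which is impossible.
\end{proof}

Fix $b\in B$. For $t$ near $b$ we identify $E_t$ with $E_b$ by parallel
transport and put
$$w(t)=\Omega_t-\Omega_b\in H_b,\qquad \Pi(t)=F^2H_t\in D,$$
where $D$ is the variety of isotropic $N$-dimensional subspaces of $H_b$.

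\begin{lemma}\label{curve}
Let $b$ be Hodge generic. The image under $(w,\Pi)$ of a nonconstant germ of a
holomorphic curve through $b$ is not contained in an algebraic subset of
$H_b\times D$ of codimension at least $N$.
\end{lemma}

\begin{proof}
Let $T$ be the smooth locus of the Zariski closure of the curve. Let $P\to T$
be the principal $G_b$-bundle of affine isometries $\iota\colon A_t\to A_b$.
Parallel transport lifts the curve to a horizontal curve $\gamma$. The
algebraic map
$$P\longrightarrow H_b\times D,\qquad
\iota\longmapsto(\iota\Omega_t-\Omega_b,\ \iota F^2H_t)$$
is equivariant, its target is homogeneous under $G_b$, and on $\gamma$ it
agrees with $(w,\Pi)$. The preimage of a subset of codimension at least $N$ has
dimension at most $\dim T+\dim G_b-N\leq\dim G_b$. By Lemmas \ref{monodromy}
and \ref{AS} it cannot contain $\gamma$.
\end{proof}

From now on we replace $B$ by its intersection with an affine chart of $|L|$.
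Let $s=(s_1,\dots,s_N)$ be the affine coordinates, translated so that $b$ is
the origin. Put $\nabla_i=\nabla_{\partial/\partial s_i}$ and
$\omega_i=\nabla_i\Omega$. For $\lambda\in H_b$ define
\begin{equation}\label{W}
W_\lambda(s)=\la\lambda,w(s)\ra
=\sum_{I\neq0}\la\lambda,\nabla^I\Omega(0)\ra\frac{s^I}{I!}.
\end{equation}
By Lemma \ref{tangent} the $\omega_i$ form a basis of $F^2H$. Hence $s$ is a
critical point of $W_\lambda$ if and only if $\lambda\perp\Pi(s)$, that is,
$\lambda\in F^1H_s$.

Let $\lambda\in F^1H_b$ and assume that the Hessian
$q_\lambda=(\la\lambda,\nabla_j\omega_i(0)\ra)_{i,j}$ is invertible. For
$e\in H_b$ and small $\varepsilon$, the function $W_\lambda+\varepsilon W_e$
has a unique critical point $s(\varepsilon)$ near $0$. We expand the critical
value:
\begin{equation}\label{Phi}
W_\lambda(s(\varepsilon))+\varepsilon W_e(s(\varepsilon))
=\sum_{n\geq2}\Phi_n(e)\,\varepsilon^n.
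\end{equation}
Each $\Phi_n$ is a homogeneous polynomial of degree $n$ in $e$. It is given by
a universal formula in the coefficients of \eqref{W} and
$(\det q_\lambda)^{-1}$, so it is a regular function of $(b,\lambda,e)$.

\begin{theorem}\label{surface}
There exist $b\in B$, a line bundle $\mathcal L$ on $S_b$ with
$\lambda=c_1(\mathcal L)\in H_b$, and an integer $m\geq3$ such that:
\begin{enumerate}
\item $q_\lambda$ is invertible;
\item if $e\in H_b$ and $\Phi_3(e)=\dots=\Phi_m(e)=0$, then $e\in F^1H_b$.
\end{enumerate}
\end{theorem}

\begin{proof}
For a nonzero $\mu\in H_b$ the set $\{\Pi\in D:\Pi\perp\mu\}$ has codimension
$N$ in $D$. Indeed, by homogeneity it is enough to check that $\Pi^\perp$ meets
the $O(H_b)$-orbit of $\mu$ in codimension $N$. This orbit is a quadric with
the origin removed, and $\Pi^\perp$ is not isotropic because $r>2N$.

Let $\mathcal F$ be the total space of $F^1H$. It is irreducible of dimension
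$r$. Over a neighbourhood of $b$, parallel transport gives a holomorphic map
$\tau$ from $\mathcal F$ to $H_b$. It is a local isomorphism exactly at the
points where the Hessian is invertible. If $b$ is Hodge generic and
$0\neq\lambda\in F^1H_b$, then $(b,\lambda)$ is isolated in
$\tau^{-1}(\lambda)$, by Lemma \ref{curve} and the previous paragraph. Hence
$\tau$ has generic rank $r$, and (1) holds on a nonempty Zariski open set
$\mathcal F'\subset\mathcal F$.

Let $(b,\lambda)\in\mathcal F'$ with $b$ Hodge generic. Suppose that
$e\notin F^1H_b$ and $\Phi_n(e)=0$ for all $n\geq3$. Then $dW_e(0)\neq0$, so
the curve $s(\varepsilon)$ is nonconstant. Differentiating \eqref{Phi} we see
that along this curve
$$\Pi\perp\lambda+\varepsilon e,\qquad \la e,w\ra=2\Phi_2(e)\,\varepsilon.$$
For each $\varepsilon\in\C$ these conditions have codimension $N+1$ in
$H_b\times D$, since $\lambda$ and $e$ are linearly independent. As
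$\varepsilon$ varies they sweep out a set of codimension at least $N$. This
contradicts Lemma \ref{curve}.

By the noetherian property there is an $m$ such that the equations
$\Phi_3=\dots=\Phi_m=0$ in $(b,\lambda,e)$ imply $\Phi_n=0$ for all $n\geq3$.
The points of $\mathcal F'$ at which (2) fails form a constructible set, and
none of them lies over a Hodge generic point. So (1) and (2) hold on a nonempty
Zariski open set $\mathcal F''\subset\mathcal F$.

Take $b$ in the image of $\mathcal F'$. By Griffiths transversality $q_\lambda$
depends only on $\lambda$ modulo $F^2$, so it is invertible for some real class
$\lambda_0$ of type $(1,1)$. Then $\tau$ is a local isomorphism at
$(b,\lambda_0)$. A proper analytic subset of a ball around $\lambda_0$ cannot
contain all its rational points. Hence $\mathcal F''$ contains a point whose
second coordinate is a rational class. Conditions (1) and (2) are unchanged
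when $\lambda$ is multiplied by a nonzero scalar, and the Lefschetz theorem on
$(1,1)$-classes finishes the proof.
\end{proof}

\section{Main Results}

In this section $K$ denotes a finite extension of $\Q_p$, with ring of integers
$\mathcal O$ and residue field $\kappa$. \'Etale cohomology is taken over
$\overline K$. We need the following results from $p$-adic cohomology.

\begin{itemize}
\item[($B_1$)] The $p$-adic \'etale cohomology of a smooth variety $U/K$ is de
Rham, with $D_{\dR}=H_{\dR}(U)$. This is compatible with duality, Gysin
sequences and cycle classes. If $U$ is the generic fibre of the complement of a
smooth relative divisor in a smooth projective $\mathcal O$-scheme, then the
cohomology is crystalline, and $D_{\cris}\subset H_{\dR}(U)$ is the rational
logarithmic crystalline cohomology of the special fibre. See [F], [Be], [DN].

\item[($B_2$)] Let $V$ be a crystalline representation, pure of weight $-1$.
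The exponential map $D_{\dR}(V)/F^0\to H^1(K,V)$ is injective. Its image
consists of the classes of the de Rham extensions $0\to V\to V'\to\Q_p\to0$,
and these are all crystalline. Up to a universal sign, the logarithm of such a
class is $\xi-\xi'$, where $\xi\in D_{\cris}(V')^{\varphi=1}$ and
$\xi'\in F^0D_{\dR}(V')$ lift $1$. See [BK, \S3] and [Ne].

\item[($B_3$)] Consider a family over $\Z_p[[s_1,\dots,s_N]]$ of smooth
projective schemes, or of complements as in ($B_1$). Assume that $K$ has
ramification index at most $p-1$, and let $\sigma$ be a point with coordinates
in the maximal ideal of $\mathcal O$. The crystalline identification of the de
Rham cohomology groups at $0$ and at $\sigma$ is given by the Taylor series of
the Gauss--Manin connection. See [BO, \S2] and [Ka, \S6].

\item[($B_4$)] Let $\mathcal S$ be smooth and projective over $\mathcal O$, and
let $\overline{\mathcal L}$ be a line bundle on its special fibre. If the
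crystalline Chern class of $\overline{\mathcal L}$ lies in
$F^1H^2_{\dR}(\mathcal S_K)$, then $\overline{\mathcal L}^{\otimes p^n}$ lifts
to $\mathcal S$ for some $n\geq0$. See [BO, Theorem 3.8].

\item[($B_5$)] Consider a smooth projective family of surfaces over an open
subset of $\mathbb A^N_{\F_p}$, with locally free Hodge cohomology and
degenerate Hodge spectral sequence. Let $M_0\subset M_1\subset M_2=H^2_{\dR}$
be the conjugate filtration, and let
$C^{-1}\colon H^{2-i}(\Omega^i)\to M_i/M_{i-1}$ be the inverse Cartier
operator. The $p$-curvature $\psi_j=\nabla_j^p$ maps $M_i$ into $M_{i-1}$. On
the graded pieces $\psi_jC^{-1}=\pm C^{-1}\theta_j$, where $\theta_j$ is the
Kodaira--Spencer operator and the sign depends only on $i$. See
[K, Theorem 3.2].
\end{itemize}

Suppose that $X$ and $\Omega$ are defined over $\Q_p$ and that $X$ has good
reduction. Put $V=H^3_{\et}(X,\Q_p(2))$. A homologically trivial cycle $Z$ of
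codimension two on $X_K$ has an Abel--Jacobi class $\AJ(Z)\in H^1(K,V)$. The
corresponding extension occurs in the cohomology of $X\setminus|Z|$, so it is de
Rham. By ($B_2$) we may define
$$a(Z)=\la\log\AJ(Z),\Omega\ra\in K,\qquad\text{where }
\log\AJ(Z)\in H^3_{\dR}(X_K)/F^2.$$
This number does not change when $K$ is enlarged.

\begin{lemma}\label{alg}
The map $a$ factors through $\Griff^2(X_{\overline\Q_p})$.
\end{lemma}

\begin{proof}
Let $Z=\Gamma_*\Delta$, where $\Delta$ is a divisor of degree zero on a smooth
projective curve $C$ and $\Gamma$ is a correspondence. The class $\AJ(\Delta)$
is the Kummer class of a point of the Jacobian, so it is the exponential of some
$x\in H^1_{\dR}(C)/F^1$, by [BK, 3.10.1]. The exponential map is functorial,
hence $\log\AJ(Z)=\Gamma_*x$. But $\Gamma_*$ maps $H^1_{\dR}(C)$ into
$F^1H^3_{\dR}(X)$, which is orthogonal to $\Omega\in F^3$.
\end{proof}

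The following theorem contains the construction of the cycles.

\begin{theorem}\label{ramified}
Assume that $X$ and $\Omega$ are defined over a finitely generated field
$k\subset\C$. For infinitely many primes $p$ there is an embedding $k\to\Q_p$
such that $X$ has good reduction and the image of $a$ is not contained in the
maximal unramified extension $\Q_p^{\mathrm{nr}}$.
\end{theorem}

\begin{proof}
\textbf{Step 1.} Take $b$, $\mathcal L$ and $m$ as in Theorem \ref{surface}. We
use the coordinates $s$ centred at $b$, and we let $\lambda$ be the de Rham
Chern class of $\mathcal L$. Choose a finitely generated subring $R\subset\C$,
smooth over $\Z$, whose field of fractions contains $k$ and over which $X$,
$\Omega$, the family of surfaces and $\mathcal L$ are defined. After localizing
$R$ we may assume the following.
\begin{enumerate}
\item[(i)] The threefold $X$ and the family of surfaces are smooth and
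projective. Their Hodge and de Rham cohomology sheaves are locally free, and
the Hodge spectral sequences degenerate.
\item[(ii)] The orthogonal decomposition $H^2_{\dR}(X)\oplus H$ of the
cohomology of the surfaces holds over $R$. The forms $\omega_i$ are a basis of
$F^2H$, and $F^1H=(F^2H)^\perp$.
\item[(iii)] The elements $(m+1)!$ and $\det q_\lambda$ are units. In
particular $\Phi_2,\dots,\Phi_m$ have coefficients in $R$.
\item[(iv)] A power of each linear form $e\mapsto\la e,\omega_i(0)\ra$ lies in
the ideal generated over $R$ by $\Phi_3,\dots,\Phi_m$.
\end{enumerate}
Condition (iv) comes from Theorem \ref{surface}(2) and the Nullstellensatz. It
ensures that Theorem \ref{surface}(2) remains true over every field to which
$R$ maps.

\medskip\noindent
\textbf{Step 2.} We choose the prime. The argument is the one used to find
ordinary reductions in [O] and [BZ].

Specialize $R$ to a number field $k'$. Fix a prime $l>2r$, and let $H_l$ be the
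$l$-adic vanishing cohomology of the specialization of $S_0$. Enlarge $k'$ so
that its Galois group acts trivially modulo $l$ on a stable lattice in
$H_l(1)$. For almost every prime $\mathfrak p$ of $k'$ with residue field
$\F_p$, the trace $t_{\mathfrak p}$ of the geometric Frobenius on $H_l$ is an
integer with $|t_{\mathfrak p}|\leq rp$. If $p$ divides $t_{\mathfrak p}$, then
$t_{\mathfrak p}/p\equiv r\pmod l$, and so $t_{\mathfrak p}=rp$. Suppose that
this happens for almost all such $\mathfrak p$. By the Chebotarev density
theorem the semisimplification of $H_l(1)$ is then trivial. This is impossible,
because $F^2H\neq0$ gives a nonzero Hodge--Tate weight.

Thus for infinitely many $p>m+2$ there is a homomorphism $R\to\F_p$ for which
the trace is prime to $p$. We fix one of them. By [KM] the trace can be
computed in crystalline cohomology. Modulo $p$ the crystalline Frobenius kills
$F^1$. Hence, writing $\overline H$ for the reduction of $H_0$ and
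$\overline S$ for that of $S_0$, we find that
\begin{equation}\label{HW}
\text{the Frobenius map $\Fr$ is not nilpotent on }\
\overline H/F^1\subset H^2(\overline S,\mathcal O_{\overline S}).
\end{equation}
Since $R$ is smooth over $\Z$, we can lift $R\to\F_p$ to an injective map
$R\to\Z_p$, by sending \'etale coordinates to algebraically independent
elements. This gives the embedding $k\to\Q_p$. From now on everything is taken
over $\Z_p$.

\medskip\noindent
\textbf{Step 3.} We compute the series $W=W_\lambda$ modulo $p$. The operators
$\psi_j$ are linear over the functions on the base. They commute with each
other and with $\nabla$, and they are skew-adjoint. The class
$\lambda\in\overline H$ is represented by a cocycle of forms $d\log u$.
Therefore it lies in $M_1$, and its image in $M_1/M_0$ is $C^{-1}$ of its class
in $H^1(\Omega^1)$. The composite of
$C^{-1}\colon H^2(\mathcal O_{\overline S})\to M_0$ with the projection to
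$H^2(\mathcal O_{\overline S})$ is $\Fr$. So ($B_5$) gives
\begin{equation}\label{psi}
\psi_i\psi_j\lambda=0,\qquad
\psi_j\lambda\equiv\pm\Fr(\theta_j\lambda)\pmod{F^1}.
\end{equation}

Let $\varpi^{p-1}=-p$ and substitute $s=\varpi y$. For $I\neq0$ the number
$\varpi^{|I|}/I!$ is divisible by $\varpi$. The coefficients
$\la\lambda,\nabla^I\Omega(0)\ra$ lie in $\Z_p$, and they tend to zero because
the $\psi_j$ are nilpotent. Hence $W(\varpi y)$ and its derivatives
$(\partial_iW)(\varpi y)$ are power series in $y$ with integral coefficients
tending to zero. We may reduce them modulo $p$ term by term.

Write $I=J+pJ'$, where all entries of $J$ are less than $p$. If $J\neq0$, then
$$\la\lambda,\nabla^I\Omega(0)\ra\equiv
\la(-\psi)^{J'}\lambda,\nabla^J\Omega(0)\ra\pmod p,$$
which vanishes for $|J'|\geq2$ by \eqref{psi}. If $J=0$ and $J'_j>0$, we write
$\nabla_j^p\Omega=\nabla_j^{p-1}\omega_j$ and move the remaining $|J'|-1$
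operators $\psi$ to $\lambda$. This shows that the coefficient vanishes modulo
$p$ for $|J'|\geq3$. Moreover, by Wilson's theorem and the congruence
$\binom{n+p}{p}\equiv1$ for $0\leq n<p$, we have
$$\frac{s_j^{\,n+p}}{(n+p)!}\equiv\frac{s_j^{\,n}}{n!}\cdot\varpi y_j^p,
\qquad \frac{s_j^{2p}}{(2p)!}\equiv\frac{(\varpi y_j^p)^2}{2}\pmod p.$$

For a class $\mu$ let $Q_\mu$ denote the Taylor polynomial of $W_\mu$ of degree
$m+1$. Put
$$e(y)=-\sum_j y_j^p\,\psi_j\lambda.$$
Since $\varpi^{m+1}$ divides $p$, we obtain the following congruence of power
series in $y$:
\begin{equation}\label{value}
W(s)\equiv Q_\lambda(s)+\varpi\,Q_{e(y)}(s)
+\varpi\,c_1(y^p)+\varpi^2c_2(y^p)\pmod{\varpi^{m+1}}.
\end{equation}
Here $y^p=(y_1^p,\dots,y_N^p)$. The linear form $c_1$ and the quadratic form
$c_2$ have coefficients in $\F_p$ and come from the terms with $J=0$. The same
computation, applied to $\partial_iW=\sum_I\la\lambda,\nabla^I\omega_i(0)\ra
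s^I/I!$, gives
\begin{equation}\label{gradient}
(\partial_iW)(s)\equiv(\partial_iQ_\lambda)(s)
+\varpi\,(\partial_iQ_{e(y)})(s)\pmod{\varpi^{m+1}},
\end{equation}
where $e(y)$ is treated as a constant in the differentiation.

\medskip\noindent
\textbf{Step 4.} We find a new critical point and evaluate $W$ there. By
\eqref{gradient} the series $\varpi^{-1}(\partial_iW)(\varpi y)$ are integral,
and modulo $\varpi$ they reduce to
\begin{equation}\label{system}
\sum_j\la\lambda,\nabla_j\omega_i(0)\ra\,y_j+\la e(y),\omega_i(0)\ra,
\qquad i=1,\dots,N.
\end{equation}
Differentiating the identity $\la F^1,F^2\ra=0$ we get
$\la\lambda,\nabla_j\omega_i\ra=-\la\theta_j\lambda,\omega_i\ra$. As
$q_\lambda$ is invertible, the map $y\mapsto x=\sum_jy_j\theta_j\lambda$ is an
isomorphism from $\overline\F_p^{\,N}$ onto
$(\overline H/F^1)\otimes\overline\F_p$. The polynomials \eqref{system} vanish
if and only if $x\equiv e(y)\pmod{F^1}$. By \eqref{psi} this equation reads
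$x=\pm\Fr(x)$, with a fixed sign.

A $p$-linear operator over $\overline\F_p$ which is not nilpotent has a nonzero
fixed vector. So by \eqref{HW} the system \eqref{system} has a zero $\eta\neq0$
over a finite field $\kappa$. The vector
$e=e(\eta)\in\overline H\otimes\kappa$ does not lie in $F^1$, since its class
modulo $F^1$ is $x\neq0$.

Let $K$ be obtained by adjoining $\varpi$ to the unramified extension of $\Q_p$
with residue field $\kappa$. The Jacobian matrix of \eqref{system} is
$q_\lambda$. By Hensel's lemma $\eta$ lifts to $y\in\mathcal O^N$ such that
$\sigma=\varpi y$ is a critical point of $W$.

We now work in the ring $\mathcal O/\varpi^{m+1}=\kappa[\varpi]/(\varpi^{m+1})$.
There $y_j^p=\eta_j^p$, so $e(y)=e$, and $c_1(y^p)$ and $c_2(y^p)$ lie in
$\kappa$. By \eqref{gradient}, $\sigma$ is a critical point of
$Q_\lambda+\varpi Q_e$ which is divisible by $\varpi$. Such a point is unique,
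because $q_\lambda$ is invertible. Therefore the critical value is given by the
universal formula \eqref{Phi} with $\varepsilon=\varpi$. By \eqref{value} we
conclude that
$$W(\sigma)\equiv c'\varpi+c''\varpi^2+\sum_{n=3}^m\Phi_n(e)\,\varpi^n
\pmod{\varpi^{m+1}},$$
with $c',c''\in\kappa$. Since $e\notin F^1$, one of the coefficients
$\Phi_n(e)$ is nonzero by (iv). On the other hand, an element of
$\mathcal O\cap\Q_p^{\mathrm{nr}}$ reduces to a constant in
$\kappa[\varpi]/(\varpi^{m+1})$. Hence
\begin{equation}\label{notnr}
W(\sigma)\notin\Q_p^{\mathrm{nr}}.
\end{equation}

\medskip\noindent
\textbf{Step 5.} It remains to express $W(\sigma)$ through cycles. The surfaces
$S_0$ and $S_\sigma$ have the same reduction $\overline S$. Let
$\overline{\mathcal L}$ be the reduction of $\mathcal L$. By ($B_3$) its
crystalline Chern class, viewed in the de Rham cohomology of $S_\sigma$, is the
parallel transport $\lambda_\sigma\in H_\sigma$ of $\lambda$. We have
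$\la\lambda_\sigma,\omega_i(\sigma)\ra=(\partial_iW)(\sigma)=0$ for all $i$, so
$\lambda_\sigma\in F^1$. By ($B_4$) there is a divisor $Z_\sigma$ on
$S_\sigma$, defined over $K$, with class $p^n\lambda_\sigma$ for some $n$. Let
$Z_0$ be a divisor of $\mathcal L$ defined over $\Q_p$. The classes of $Z_0$
and $Z_\sigma$ lie in the vanishing cohomology, so both cycles are
homologically trivial on $X$, with rational coefficients.

For $t=0$ or $t=\sigma$ let $V_t$ be the image of $V$ in the cohomology of
$U_t$, and consider the Gysin sequence
$$0\longrightarrow V_t\longrightarrow H^3_{\et}(U_t,\Q_p(2))
\longrightarrow H_{t,\et}(1)\longrightarrow0.$$
Its pullback by the class of $Z_t$ represents the image of $\AJ(Z_t)$ in
$H^1(K,V_t)$. By ($B_1$), both sequences have the same $D_{\cris}$, which
depends only on the special fibre. Since $V_t$ has weight $-1$, the class
$c_1(\overline{\mathcal L})$ has a unique $\varphi$-invariant lift $\xi$ to the
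middle term. Let $\xi_t$ be its image in $H^3_{\dR}(U_t)$. The class
$\Omega_t\in F^3E_t$ annihilates $F^2H^3_{\dR}(U_t)$, so the second lift in
($B_2$) does not contribute to the pairing with $\Omega_t$. Thus, up to a
common sign,
$$a(Z_0)=\la\xi_0,\Omega_0\ra,\qquad
a(Z_\sigma)=p^n\la\xi_\sigma,\Omega_\sigma\ra.$$

By ($B_3$) the class $\xi_\sigma$ is the parallel transport of $\xi_0$. For
$I\neq0$ the class $\nabla^I\Omega(0)$ lies in $H_0$, where $\xi_0$ acts, up to
sign, through its residue $\lambda$. Therefore
$$\la\xi_\sigma,\Omega_\sigma\ra
=\sum_I\la\xi_0,\nabla^I\Omega(0)\ra\frac{\sigma^I}{I!}
=\la\xi_0,\Omega_0\ra\pm W(\sigma).$$
We obtain $a(Z_\sigma-p^nZ_0)=\pm p^nW(\sigma)$, and the theorem follows from
\eqref{notnr}.
\end{proof}

\begin{theorem}\label{main}
Let $X$ be a smooth projective threefold with trivial canonical bundle over an
algebraically closed field of characteristic zero. Then
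$\Griff^2(X)\otimes\Q$ has infinite dimension.
\end{theorem}

\begin{proof}
The Griffiths group does not change under extensions of algebraically closed
fields, so we may take the ground field to be $\C$. Suppose that
$\Griff^2(X)\otimes\Q$ is spanned by finitely many cycles. Let $k\subset\C$ be
a finitely generated field over which $X$, $\Omega$ and these cycles are
defined, and embed $k$ in $\Q_p$ as in Theorem \ref{ramified}. Then
$\Griff^2(X_{\overline\Q_p})\otimes\Q$ is spanned by cycles defined over
$\Q_p$. By Lemma \ref{alg} all values of $a$ lie in $\Q_p$, which contradicts
Theorem \ref{ramified}.
\end{proof}

\section{Corollaries of Theorems \ref{ramified} and \ref{main}}

We begin with the case of number fields.

\begin{theorem}\label{galois}
Let $X$ be a smooth, projective, geometrically connected threefold with trivial
canonical bundle over a number field $k$. Then the action of
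$\operatorname{Gal}(\bar k/k)$ on $\Griff^2(X_{\bar k})\otimes\Q$ has infinite
image.
\end{theorem}

\begin{proof}
Otherwise the Galois group of some finite extension $k'/k$ acts trivially.
Averaging over conjugates, we see that every class is represented by a cycle
with rational coefficients defined over $k'$. For every embedding $k'\to\Q_p$
at which $X$ has good reduction, the values of $a$ then lie in $\Q_p$. This
contradicts Theorem \ref{ramified} for $k'$.
\end{proof}

Theorem \ref{main} also gives cycles on varieties of higher dimension.

\begin{theorem}\label{dominant}
Let $X$ be as in Theorem \ref{main}, and let $Y$ be a smooth, connected,
projective variety of dimension $d$ with a dominant rational map $f$ to $X$.
Then $\Griff^2(Y)\otimes\Q$ has infinite dimension. If $f$ is a morphism, the
same holds for $\Griff^j(Y)\otimes\Q$ whenever $2\leq j\leq d-1$.
\end{theorem}

\begin{proof}
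Blowing up a smooth centre does not change $\Griff^2\otimes\Q$, so we may
assume that $f$ is a morphism. Let $h$ be an ample class on $Y$. By the
projection formula $f_*(h^{d-3}\cdot f^*Z)$ is a fixed positive multiple of
$Z$. Hence $Z\mapsto h^{j-2}\cdot f^*Z$ embeds $\Griff^2(X)\otimes\Q$ in
$\Griff^j(Y)\otimes\Q$.
\end{proof}

\begin{corollary}
Let $A$ be an abelian variety of dimension $g$ over an algebraically closed
field of characteristic zero. If $A$ has a quotient of dimension three, then
$\Griff^j(A)$ has infinite rank for $2\leq j\leq g-1$. In particular, this
holds for every abelian threefold and for every product of at least three
elliptic curves. \qed
\end{corollary}

\end{document}
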